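# On the connectivity of solutions to random continuous constraint satisfaction problems

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the manifold on which $M=\alpha N$ Gaussian random polynomials on the sphere $S^{N-1}$ all take a target value $V_0$. Its average Euler characteristic has been used to define topological phases, but does not determine whether the manifold is connected. We count the connected components directly. For every nonlinear polynomial covariance without a constant term, we find the exact exponential rate of their average number at all $0<\alpha<1$ and all $V_0$. Below an explicit value $V_{\rm c}$, we prove that a typical manifold is connected and that its homotopy groups vanish up to a degree proportional to $N$. For homogeneous equations of any degree $p\ge3$ we prove that this threshold is sharp: immediately above it, a typical manifold has exponentially many spherical components. The threshold lies strictly below the shattering value obtained from the Euler characteristic. For large degree we obtain the typical growth rate throughout the disconnected phase.

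## 1 Introduction

A basic question about a constraint satisfaction problem is whether any two solutions can be joined by a path of solutions. For smooth equality constraints, as in overparameterized regression and vertex models of tissues, it is a question about the components of a random manifold. Here we address it in a standard mean-field model.

Let $V_1,\dots,V_M$ be independent centered Gaussian polynomials on the unit sphere $S^{N-1}$ with
$$\mathbb E\,V_k(\mathbf x)V_k(\mathbf x')=f(\mathbf x\cdot\mathbf x').$$
The polynomial $f$ has nonnegative coefficients, and we assume $f(0)=0$, $f(1)=1$ and $f''(1)>0$. Each $V_k$ is a weighted sum of tensors with independent standard normal entries, contracted with $\mathbf x$. The model is *pure* if $f(q)=q^p$. For fixed $V_0\ge0$ and $M/N\to\alpha\in(0,1)$, we study
$$\Omega=\{\mathbf x\in S^{N-1}: V_k(\mathbf x)=V_0\text{ for all }k\}$$
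and its number of components $b_0(\Omega)$.

Kent-Dobias [1] computed the average Euler characteristic of $\Omega$ and distinguished five regimes. Their boundaries include an onset value $V_{\rm on}$ and a shattering value $V_{\rm sh}$, beyond which the manifold was interpreted as having many small spherical pieces. As that paper notes, the Euler characteristic is an alternating sum, so it can suggest such a picture but cannot establish it. Other work on this model concerns the existence of solutions [2,3], the volume of the zero set [4], and the stationary points of the associated least-squares cost [5,6].

More is known for a single equation, where $\Omega$ is a level set of a spherical spin glass. Critical points were counted on average in [7,8,9], and Subag [10] showed by a second moment calculation that the pure-model count is typical at low energies. Gayet [11] used Morse theory to obtain the average number of spherical components of pure-model level sets beyond the threshold energy. Betti numbers for a fixed number of quadrics were studied in [12]. We adapt the methods of [8,10,11] to a number of equations proportional to $N$. The direction of the Lagrange multipliers then has an extensive entropy, and this separates the loss of connectivity from $V_{\rm sh}$.

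Section 2 introduces the effective action for the number of components and states the two theorems. Section 3 compares them with the Euler characteristic, and Section 4 concludes. The proofs are in Appendices A–D.

## 2 The number of connected components

### 2.1 Definition and derivation

The law of $V=(V_1,\dots,V_M)$ is invariant under rotations of $\mathbb R^M$, so we may take the target vector to be $(0,\dots,0,\sqrt M V_0)$. Put $Z_0=S^{N-1}$ and $Z_j=\{V_1=\dots=V_j=0\}$. In the chain
$$Z_0\supset Z_1\supset\dots\supset Z_{M-1}\supset\Omega,\tag{1}$$
the $j$th step passes to a level set $L$ of $V_j$ on $Z_{j-1}$. Almost surely this function is Morse and the level is regular.

The *index* and *coindex* of a critical point are the numbers of negative and positive eigenvalues of its Hessian. By Morse theory [13], $Z_{j-1}$ is obtained from $L$, up to homotopy, by attaching one cell for each critical point. The dimension of the cell is the index if the point lies above the level, and the coindex if it lies below. Only 1-cells can merge components, and each component of a superlevel set contains a local maximum. Hence
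$$b_0(L)\le b_0(Z_{j-1})+\#\{\text{index }1,\text{ above}\}+\#\{\text{coindex }1,\text{ below}\},\tag{2}$$
$$b_0(L)\le\#\{\text{coindex }0,\text{ above}\}+\#\{\text{index }1,\text{ above}\}.\tag{3}$$
If there are no cells of low dimension, $L$ inherits the low homotopy groups of $Z_{j-1}$, as in the Morse-theoretic proof of the Lefschetz hyperplane theorem [13]. Conversely, a stable local maximum just above the level is surrounded by a small spherical component of $L$.

Both directions require the number of critical points of small coindex. Write
$$\beta=\frac{1-\alpha}{\alpha},\qquad H=(1+\beta)\log(1+\beta)-\beta\log\beta,$$
$$f_1=f'(1),\qquad f_2=f''(1),\qquad \sigma^2=f_2+f_1-f_1^2.$$
Then $f_1\ge1$ and $0\le\sigma^2\le f_2$, with $\sigma=0$ exactly for pure models. Let $\Phi(y)=\int_{-2}^2\log|y-s|\,\sqrt{4-s^2}\,ds/2\pi$. For $y=g+1/g$ with $0<g\le1$, one has $\Phi(y)=g^2/2-\log g$ and $\Phi'(y)=g$.

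Appendix A shows that critical points of $V_M$ on $Z_{M-1}$ with value $\sqrt M v$ are governed by the action
$$\mathcal S(v,y,t)=\frac\alpha2\Big\{H+\log f_1+\beta\Big[\log\frac{f_2}{f_1}+1+2\Phi(y)\Big]-v^2+\log(1-t^2)-\frac{(\sqrt{\beta f_2}\,y-f_1tv)^2}{\sigma^2}\Big\}.\tag{4}$$
Here $t$ is the overlap of the normalized Lagrange multiplier with the target direction, and $y$ is the shift of the semicircular Hessian spectrum. When $\sigma=0$, the last term is replaced by the constraint that its numerator vanish. Small coindex requires $y\ge2$, so we define
$$\Sigma(v)=\sup_{y\ge2,\ 0\le t<1}\mathcal S(v,y,t),\qquad V_{\rm c}=\inf\{v\ge0:\Sigma(v)\ge0\},\tag{5}$$
with $\sup\emptyset=-\infty$.

**Theorem 1.** *For every $f$ as above and every $\alpha\in(0,1)$, the value $V_{\rm c}$ is finite, and the following hold.*

1. *If $V_0<V_{\rm c}$, there is $\lambda>0$ such that for large $N$, with probability at least $1-e^{-\lambda N}$, the manifold $\Omega$ is nonempty and connected and $\pi_i(\Omega)=0$ for $1\le i\le\lambda N$. Moreover $\mathbb E\,b_0(\Omega)\to1$.*
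2. *If $V_0\ge V_{\rm c}$, then $\frac1N\log\mathbb E\,b_0(\Omega)\to\Sigma(V_0)$.*

### 2.2 Features of the effective action

For a pure model, put $P=p-1$ and $\kappa=t^2/(1-t^2)$. The constraint in (4) is $t^2v^2=\beta Py^2/p$, so $\Sigma(v)$ is finite only when $v>2\sqrt{\beta P/p}$.

At fixed $v$, the derivative of $\mathcal S$ with respect to $\log y$ is $\alpha[\beta(1+g^2)-\kappa]$, which decreases with $y$. There are therefore two branches, separated by
$$V_{\rm m}^2=2(1+2\beta)P/p.$$

For $v\le V_{\rm m}$ the dominant maxima are marginal, with $y=2$. On this branch $\kappa$ decreases from $\infty$ to $2\beta$ as $v$ increases, and
$$\Sigma(v)=\frac\alpha2\Big[H+\log p+\beta(2+\log P)-v^2+\log\Big(1-\frac{4\beta P}{pv^2}\Big)\Big].\tag{6}$$
For $v>V_{\rm m}$ they are stable, with $g<1$ and
$$\kappa=\beta(1+g^2),\qquad v^2=\frac Pp(1+g^{-2})(1+\beta+\beta g^2).\tag{7}$$
In particular $\kappa\ge\beta$ on both branches. For $p\ge3$, Appendix D shows that $\Sigma$ becomes positive on the marginal branch. Thus $V_{\rm c}$ is the smaller positive root of
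$$p\,e^H(e^2P)^\beta\Big(1-\frac{4\beta P}{pv^2}\Big)=e^{v^2}.\tag{8}$$

### 2.3 Topological phases of typical samples

An exponentially large average could be caused by rare samples. The next theorem excludes this, and in particular shows that $V_{\rm c}$ is a sharp threshold.

**Theorem 2.** *Let $f(q)=q^p$ and $\alpha\in(0,1)$. Then*
$$\frac1N\log b_0(\Omega)\to\Sigma(V_0)>0\quad\text{in probability}$$
*in each of the following cases:*

- *(a) $p\ge3$ and $V_{\rm c}<V_0\le V_+$, where $V_+>V_{\rm c}$ is given explicitly in Appendices D.3 and D.4;*
- *(b) $p\ge5$ and $\Sigma(V_0)>\frac{1-\alpha}2\log\frac1{1-\alpha}$;*
- *(c) $p\ge1536$ and $\Sigma(V_0)>0$.*

*The same limit holds for the number of components diffeomorphic to $S^{N-M-1}$.*

If $V_0>V_{\rm c}$ and $\Sigma(V_0)<0$, Theorem 1 and Markov's inequality show that $\Omega$ is empty with high probability. In case (c) the description is therefore complete away from the zeros of $\Sigma$. As $V_0$ increases, the manifold is first highly connected, then has $e^{N\Sigma(V_0)+o(N)}$ components, and is finally empty. The constant 1536 has not been optimized.

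## 3 Implications for the phase diagram of the Euler characteristic

For pure models in our normalization, the boundaries found in [1] are
$$V_{\rm on}^2=\beta+\sqrt{\beta(1+\beta)},\qquad V_{\rm sh}^2=\frac Pp\big(\sqrt\beta+\sqrt{1+\beta}\big)^2.$$

**Connectivity is lost before shattering.** On the marginal branch, $v^2=4\beta(1+1/\kappa)P/p$. At $V_+$ we have $\kappa\ge\max(6\beta,3/2)$. Hence, for every $p\ge3$ and every $\alpha$,
$$V_{\rm c}^2<V_+^2\le\frac Pp\Big(4\beta+\frac23\Big)<V_{\rm sh}^2.$$
Also $V_+^2\le20\beta/3$, so for $\alpha$ near 1 the manifold disconnects even before $V_{\rm on}$. As $\alpha\to0$, both $\alpha V_{\rm c}^2$ and $\alpha V_{\rm sh}^2$ tend to the squared threshold energy $4P/p$, so the distinction disappears in the spin glass limit.

For example, take $p=3$ and $\alpha=\frac12$. Equation (8) reads $24e^2(1-8/(3v^2))=e^{v^2}$, with smaller root $v^2\simeq3.012$. In the normalization $f=q^3/2$ of [1] this is $V_{\rm c}\simeq1.227$, compared with $V_{\rm on}\simeq1.099$ and $V_{\rm sh}\simeq1.394$.

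**The Euler characteristic can undercount components after shattering.** The equatorial action of [1] is a stationary value, in $X$, of
$$\mathcal S_\chi=\frac12\log X-\frac\alpha2\log\frac{X+P}p-\frac{\alpha v^2}2\,\frac{X-1}{X+P}.$$
The stationary points are $X=(1+\beta)P/(\beta g^2)$ with $g$ solving (7). For $v\ge V_{\rm sh}$ we take the smaller root $g$, which reproduces the satisfiability value $1.440$ reported in [1] for the example above. Substitution gives $\mathcal S_\chi=\Sigma$ when $g\le1$, that is, when $v\ge V_{\rm m}$. In this range our theorems support the interpretation of the Euler characteristic as a count of spheres.

For $V_{\rm sh}\le v<V_{\rm m}$, however, $g>1$. Both actions have $v^2$-derivative $\frac\alpha2(\kappa/v^2-1)$, and $\kappa$ is larger for $\mathcal S_\chi$ because $g+1/g>2$. Since the actions agree at $V_{\rm m}$, we have $\mathcal S_\chi<\Sigma$ on this interval.

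**Mixed models.** The action in [1] depends only on $f(1)$ and $f'(1)$, whereas $\Sigma$ also depends on $f''(1)$. Take $V_0=0$ and $f=(1-\nu)q+\nu q^p$ with $\nu=p^{-3/2}$, and compare it with the linear–quadratic mixture having the same $f'(1)$. By (12) below, as $p\to\infty$ the value $\Sigma(0)$ tends to $+\infty$ for the first model and to $-\infty$ for the second. For large $p$, the first has exponentially many components on average and the second is connected with high probability, although their Euler-characteristic actions coincide.

## 4 Conclusion

We have found the exponential rate of the average number of components of the solution manifold, and a region in which the manifold is typically highly connected. For pure models of degree at least three, this region ends at a sharp threshold that is distinct from the shattering value.

Above $V_{\rm c}$ and outside the cases of Theorem 2, our result concerns the average and gives only an upper bound for typical samples. For pure models with $p\ge3$, condition (16) is a sufficient test for typicality at any further parameter values. We have also not determined how volume is shared among the components. One component may carry almost all of it beyond $V_{\rm c}$, and locating its breakup would be relevant to the dynamical questions raised in [1].

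## Appendix A: Counting constrained critical points

### A.1 The Kac–Rice formula

We use the following standard result [14, Ch. 6]. Let $F$ be a smooth Gaussian field with as many components as variables and a nondegenerate law at each point. Then its zeros are almost surely nondegenerate, and the mean number of zeros with a given property is
$$\int \varphi_F(0)\,\mathbb E\big[\,|\det dF|\,\mathbf 1_{\rm property}\mid F=0\big],$$
where $\varphi_F$ is the density of $F$ at the point of integration.

Put $n=N-j$. Critical points of $V_j$ on $Z_{j-1}$ correspond to zeros of
$$F(\mathbf x,\mathbf u)=\Big(V_1(\mathbf x),\dots,V_{j-1}(\mathbf x),\ \textstyle\sum_{i\le j}u_i\nabla V_i(\mathbf x)\Big),$$
where $\mathbf u\in S^{j-1}$ and $t=u_j>0$. Let $A$ be the matrix whose rows are the first $j-1$ spherical gradients, and let $\bar{\mathbf u}=(u_1,\dots,u_{j-1})$.

At a zero, varying $\mathbf u$ changes the last component of $F$ by $A^T(\delta\bar{\mathbf u}-\bar{\mathbf u}\,\delta t/t)$. The map from $\delta\mathbf u\in\mathbf u^\perp$ to the vector in parentheses has determinant $1/t$ in absolute value. The block form of $dF$ then gives
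$$|\det dF|=t^{-1}\det(AA^T)\,\big|\det\operatorname{Hess}(\mathbf u\cdot V)|_{\ker A}\big|.\tag{9}$$

Condition on $F=0$ and $V_j(\mathbf x)=h$. Then $A=\sqrt{f_1}\,(I-\bar{\mathbf u}\bar{\mathbf u}^T)^{1/2}\Gamma$, where $\Gamma$ is a $(j-1)\times(N-1)$ standard Gaussian matrix. Hence
$$\mathbb E\det AA^T=f_1^{j-1}t^2(N-1)!/n!.$$
The radial derivative of $\mathbf u\cdot V$ is $f_1th+\sigma\zeta$ with $\zeta$ standard normal. The tangential block of the Euclidean Hessian is a GOE matrix, and these objects are mutually independent. Therefore
$$\operatorname{Hess}(\mathbf u\cdot V)|_{\ker A}=\sqrt{nf_2}\,(W-y),\qquad y=\frac{f_1th+\sigma\zeta}{\sqrt{nf_2}},\tag{10}$$
where $W$ is an $n\times n$ GOE matrix with limiting spectrum $[-2,2]$. The Hessian of $V_j$ on $Z_{j-1}$ is this matrix divided by $t$.

It follows that the mean number of critical points with a given property is
$$C_{N,j}\;\mathbb E\big[t\,|\det(W-y)|\,\mathbf 1_{\rm property}\big],\tag{11}$$
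provided the property depends only on $h,t,\zeta$ and the spectrum of $W$. Here $h$ is standard normal, $\mathbf u$ is uniform on the hemisphere, and
$$C_{N,j}=\frac{|S^{N-1}||S^{j-1}|\,f_1^{j-1}(N-1)!\,(nf_2)^{n/2}}{2\,(2\pi)^{(j-1)/2}(2\pi f_1)^{(N-1)/2}\,n!}=N^{O(1)}\binom Nj^{1/2}f_1^{j/2}\Big(\frac{ef_2}{f_1}\Big)^{n/2}.$$
For $j=M$, the density of $t$ is $N^{O(1)}(1-t^2)^{(M-3)/2}$. Replacing the determinant by $e^{n\Phi(y)}$ gives the action (4).

### A.2 Upper bounds

For $\sigma>0$ and $0\le a\le1$, define
$$2\Sigma_0(a)=-a\log a-(1-a)\log(1-a)+a\log f_1+(1-a)\Big[\log\frac{f_2}{f_1}+2-\frac{4f_2}{\sigma^2}\Big].\tag{12}$$
For $\sigma=0$ put $\Sigma_0=-\infty$. Since $\sigma^2\le f_2$ and $\Phi'\le1$, the supremum (5) for $v\le0$ is attained at $t=0$, $y=2$. Thus $\Sigma(0)=\Sigma_0(\alpha)$, and for $v\ge0$,
$$\Sigma(-v)=\Sigma(0)-\alpha v^2/2\le\Sigma(v).$$

**Lemma 3.** *Let $I$ be a closed interval, possibly unbounded, and let $b$ be real. In each case below there is $\lambda>0$ such that the stated mean is at most $e^{Nb}$ for large $N$.*

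1. *If $b>\sup_I\Sigma$: the mean number of critical points of $V_M$ on $Z_{M-1}$ with value in $\sqrt M I$ and coindex at most $\lambda N$.*
2. *If $b>\sup_{a\le\alpha}\Sigma_0(a)$: the mean number, summed over $j\le M$, of critical points of $V_j$ on $Z_{j-1}$ with nonpositive value and coindex at most $\lambda N$.*

*By the symmetry $V\to-V$, both bounds also hold with values negated and coindex replaced by index.*

*Proof.* For a fixed Lipschitz function $\phi$, the statistic $\operatorname{tr}\phi(W)$ is an $O(1)$-Lipschitz function of standard Gaussian variables. It is therefore sub-Gaussian with a constant independent of $n$ [15].

Apply this to $\phi(s)=\log\max(|s-y|,\delta')$ with $\delta'$ small. Together with the semicircle law it gives, for any $\delta>0$ and large $n$,
$$\mathbb E\det(W-y)^2\le e^{2n(\Phi(y)+\delta)}\quad\text{uniformly in }y.$$
Apply it also to a bump function supported in $(2-\delta,2)$. For small $\lambda$, the probability that $W$ has at most $\lambda N$ eigenvalues above $2-\delta$ is then at most $e^{-cN^2}$. By Cauchy–Schwarz, the region $y<2-\delta$ contributes superexponentially little to (11).

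On $y\ge2-\delta$ use Laplace's upper bound. The tails are negligible because $\Phi(y)\le\log(2+|y|)$. The action is upper semicontinuous with compact superlevel sets, so letting $\delta\to0$ proves the first claim.

For $h\le0$ and $y>0$, the conditional density of $y$ is at most $N^{O(1)}e^{-nf_2y^2/2\sigma^2}$, and this region is empty if $\sigma=0$. This bound is uniform in $j$ and gives the second claim. ∎

## Appendix B: From critical points to components

### B.1 The shape of $\Sigma$

**Lemma 4.** *Let $V_*$ be the smallest maximizer of $\Sigma$ on $[0,\infty)$. Then $\Sigma$ is nondecreasing on $(-\infty,V_*]$ and nonincreasing on $[V_*,\infty)$. If $V_*>0$ or $\Sigma(0)<0$, then $\Sigma_0(a)\le\Sigma(0)$ for all $a\le\alpha$.*

*Proof.* Set $r=tv$. Then $2\mathcal S/\alpha$ is a concave function of $(y,r)$ plus
$$J(v,r)=\log(1-r^2/v^2)-v^2.$$
For fixed $r$, $J$ is concave in $\log v$, and its maximizer $v(r)$ is given by $r^2=v^4/(1+v^2)$. The maximum value has $r$-derivative $-2\sqrt{1+v(r)^2}$, so it is concave in $r$.

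Consequently the pairs $(y,r)$ with $\max_v\mathcal S>b$ form a convex set. Each such pair contributes to $\{v\ge0:\Sigma(v)>b\}$ an interval containing $v(r)$. Since $v(r)$ is continuous, the union of these intervals is an interval. This proves the monotonicity for $v\ge0$, and the formula for $\Sigma(-v)$ covers the rest.

For the last claim we may assume $\sigma>0$. The function $\Sigma_0$ is concave and $\Sigma_0(1)=\frac12\log f_1\ge0$, which settles the case $\Sigma(0)<0$.

If $V_*>0$, then $(y,r)=(2,0)$ does not maximize the concave function $\max_v\mathcal S$. Its $y$-derivative there is negative, so its $r$-derivative is positive. This says $2f_1\sqrt{\beta f_2}>\sigma^2$. With $Y=2f_2/\sigma^2$ we obtain
$$2\Sigma_0'(\alpha)=\log(\beta f_1^2/f_2)-2+2Y>2(Y-1-\log Y)\ge0,$$
and concavity finishes the proof. ∎

### B.2 Stable maxima produce spheres

Fix $(v,y,t)$ with $y>2$, $0<t<1$ and $\mathcal S(v,y,t)$ finite. Call a critical point of $V_M$ on $Z_{M-1}$ *good* if:

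1. its parameters $(h/\sqrt M,y,t)$ are within $o(1)$ of the fixed ones;
2. the least singular value of $A$ is at least $\sqrt N/C$, and the Hessian is at most $-\sqrt N/C$;
3. $|\det dF|=J_Ne^{o(N)}$, where $J_N=f_1^{M-1}\frac{(N-1)!}{n!}(nf_2)^{n/2}e^{n\Phi(y)}$;
4. the coefficient tensors of the map $V$ have injective norm at most $C\sqrt N$.

The error terms denote fixed deterministic tolerances, chosen to vanish sufficiently slowly on their respective scales. The constant $C$ can be chosen locally uniformly in $(v,y,t)$.

Under the conditioning of Appendix A and given property 1, properties 2–4 have probability tending to one. For 2 and 3, use the convergence of the spectral edges of $W$ and $\Gamma\Gamma^T/N$, the semicircle law, and the representation of $\det\Gamma\Gamma^T$ as a product of independent $\chi^2$ variables with order $N$ degrees of freedom. For 4, the unconditioned tensors have norm $O(\sqrt N)$ by a net argument. Conditioning $O(N)$ linear functionals changes the coefficients by a vector of Euclidean norm $O(\sqrt N)$.

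The number $\mathcal N$ of good points therefore satisfies
$$\mathbb E\,\mathcal N=e^{N\mathcal S(v,y,t)+o(N)}.\tag{13}$$

**Lemma 5.** *There are $r_0,\delta_0>0$, depending only on $C$ and $f$, with the following properties for large $N$. No other critical point lies within $3r_0$ of a good point. If $0<v-V_0\le\delta_0$, then $\Omega$ has a component diffeomorphic to $S^{N-M-1}$ within distance $r_0$ of each good point. These components persist under every change of the coefficients of Euclidean norm at most $\delta_1\sqrt N$, for some $\delta_1>0$ independent of $N$.*

*Proof.* By property 4, the first three derivatives of $V/\sqrt N$ are bounded in operator norm, uniformly in $N$. By property 2 and the implicit function theorem, $Z_{M-1}$ near a good point is a graph over a ball $B\subset\ker A$. The radius of $B$ and the $C^3$ bounds on the graph are independent of $N$.

Let $\phi$ be $V_M/\sqrt N$ in this chart. After shrinking $B$, we have $\nabla^2\phi\le-1/(2C)$ on $B$. The center is then the only critical point in $B$, which gives the separation.

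On the boundary of a smaller ball of fixed radius $r_1$, we have $\phi\le\phi(0)-r_1^2/(4C)$. At the center, $\phi$ exceeds the target level by $\sqrt\alpha(v-V_0)+o(1)$. For small $\delta_0$, the level set in this ball is therefore the smooth boundary of a convex body. It is a sphere, and it is open and closed in $\Omega$.

A change of coefficients of norm $\delta_1\sqrt N$ changes $V/\sqrt N$ by $O(\delta_1)$ in $C^3$. For small $\delta_1$ it preserves the graph representation, the strict concavity and both comparisons with the level. ∎

### B.3 Proof of Theorem 1

Suppose first that $\Sigma(V_*)<0$. By Lemmas 3 and 4, with high probability the first $M-1$ steps of (1) involve no cells of dimension at most $\lambda N$. Then $Z_{M-1}$ is nonempty. But Lemma 3 also says that $V_M$ has no maximum on it, a contradiction. Hence $\Sigma(V_*)\ge0$ and $V_{\rm c}\le V_*$.

Now let $V_0<V_*$. By Lemmas 3 and 4, for every $b>\Sigma(V_0)$ the mean number of cells of dimension at most $\lambda N$ in the whole chain (1) is at most $e^{Nb}$.

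If $V_0<V_{\rm c}$, we can take $b<0$. With probability at least $1-e^{Nb}$, every inclusion in (1) then induces a bijection on $\pi_i$ for $0\le i\le\lambda N-1$. Since $S^{N-1}$ is $(N-2)$-connected, this proves part 1 after decreasing $\lambda$, with the statement about the mean following from (2).

If $V_{\rm c}\le V_0<V_*$, iterating (2) gives $\mathbb E\,b_0\le1+e^{Nb}$. As $\Sigma(V_0)\ge0$, this is the upper bound in part 2. If $V_0\ge V_*$, use (3) instead. Its two terms have rates at most $\Sigma(V_0)$ and $\Sigma(-V_0)\le\Sigma(V_0)$.

For the lower bound, choose $y>2$ and $t\in(0,1)$ with $\mathcal S(V_0,y,t)$ close to $\Sigma(V_0)$. Then take $v$ slightly larger than $V_0$, keeping $tv$ fixed in a pure model. Lemma 5 gives $b_0\ge\mathcal N$, and (13) completes the proof. ∎

## Appendix C: The second moment

Let $f=q^p$ with $p\ge3$. Write
$$\tau=1-t^2,\qquad w=\tau v^2,\qquad \varepsilon^2=Py^2/p,$$
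so that $t^2v^2=\beta\varepsilon^2=\kappa w$. For an overlap $q$, put
$$z=q^{2P},\quad k=\frac{2q^p}{1+q^p},\quad D=\frac{1-q^{2p}}{1-q^2},\quad D_P=\frac{1-q^{2P}}{1-q^2},$$
and for $0<q<1$ put
$$R=\frac{D_P}{q^{P-1}}>P,\qquad G=k\,\frac{R-1}{R+P}.$$

Critical points come in antipodal pairs. By Lemma 5, two good points with $\mathbf x'\ne\pm\mathbf x$ therefore have overlap $|q|\le1-c$. Pairs with $\mathbf x'=\pm\mathbf x$ contribute at most $2\,\mathbb E\mathcal N$ to $\mathbb E\mathcal N^2$.

For the other pairs we use the two-point Kac–Rice formula. By the definition of a good point, the product of Jacobians is at most $J_N^2e^{o(N)}$. Only the Gaussian density remains to be computed.

Let $\rho$ be the overlap of the directions of $\bar{\mathbf u}$ and $\bar{\mathbf u}'$. Up to $o(1)$, the overlap of $\mathbf u$ and $\mathbf u'$ is $s=t^2+\tau\rho$. Relative to the product of the one-point integrands there are four factors, which we give to exponential order.

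- The overlaps contribute $(1-q^2)^{N/2}(1-\rho^2)^{M/2}$.
- The values $V(\mathbf x),V(\mathbf x')$ contribute $(1-q^{2p})^{-M/2}e^{Mv^2k/2}$.
- The gradient components orthogonal to $\mathbf x$ and $\mathbf x'$ have correlation $sq^P$, and contribute $(1-s^2z)^{-N/2}$.
- The two derivatives along the great circle, each directed toward the other point, contribute $\exp[-Mt^2v^2\mu^2/(a+bs)]$.

For the last factor, Gaussian regression on the values gives both derivatives mean $\mu t\sqrt Mv$ and variance $a$, with covariance $bs$, where
$$\mu=\frac{pq^P\sqrt{1-q^2}}{1+q^p},\qquad a=p\Big(1-\frac{pz}D\Big),\qquad b=pq^{p-2}\Big(\frac pD-1\Big).$$
For $0<q<1$,
$$a\pm b=\frac{pq^{p-2}(1-q^2)(R\pm P)}{1\pm q^p}>0,\qquad \frac{2\mu^2}{a+b}=k-G.$$
Since $a$ and $|b|$ are even in $q$, the two-point law is uniformly nondegenerate for $|q|\le1-c$.

Altogether,
$$\mathbb E\mathcal N^2\le2\,\mathbb E\mathcal N+(\mathbb E\mathcal N)^2\exp\big[\tfrac M2\sup\Psi+o(N)\big],$$
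$$\Psi(q,\rho)=(1+\beta)\log\frac{1-q^2}{1-s^2z}+\log\frac{1-\rho^2}{1-q^{2p}}+v^2k-\frac{2\beta\varepsilon^2\mu^2}{a+bs}.$$
Now use $a+bs\le a+|b|$, $|s|\le t^2+\tau|\rho|$, $k(q)\le k(|q|)$ and $\mu(q)^2\ge\mu(|q|)^2$. These give $\Psi(q,\rho)\le\bar\Psi(|q|)$, where
$$\bar\Psi(q)=\beta(\varepsilon^2G-\log D_P)+K-\log D+wk,\tag{14}$$
$$K=\sup_{0\le\rho<1}\log\frac{(1-\rho^2)(1-z)^\beta}{(1-s^2z)^{1+\beta}},\tag{15}$$
and $\bar\Psi(0)=0$.

**Lemma 6.** *Suppose that $\Sigma(V_0)>0$ and that, at the maximizer in (5) for $v=V_0$,*
$$\bar\Psi(q)\le-cq^2\quad\text{for some }c>0\text{ and all }0<q<1.\tag{16}$$
*Then the conclusions of Theorem 2 hold.*

*Proof.* Condition (16) is stable under small changes of $(\varepsilon,w,\tau)$. Indeed $0\le G\le k\le2q^p$, and the $\tau$-derivative of the logarithm in (15) is at most $2(1+\beta)z/\tau$ in absolute value. We may therefore choose $(v,y,t)$ as in Appendix B.3, with $\mathcal S$ positive and arbitrarily close to $\Sigma(V_0)$, and with $\sup\Psi\le0$.

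By the Paley–Zygmund inequality, the event $\mathcal N\ge\frac12\mathbb E\mathcal N$ has probability $e^{-o(N)}$. By Gaussian concentration, its $\delta_1\sqrt N$-neighborhood in coefficient space has probability tending to one. On this neighborhood, Lemma 5 gives at least $\frac12\mathbb E\mathcal N$ spherical components. The matching upper bound follows from Theorem 1 and Markov's inequality. ∎

## Appendix D: Verification of the second moment condition

All parameters are now taken at the maximizer in (5), and $\Sigma=\Sigma(V_0)$. Put
$$\xi=q^P,\qquad T=1-k,\qquad \Lambda=p\tau e^H,\qquad \ell=\max(4\beta,e^H),\qquad \gamma=\kappa/\ell.$$
We have $z\le k\le2\xi/(1+\xi)$. The arithmetic–geometric mean inequality gives $D\ge p\xi$ and $D\ge1+Pq^p$, and also $D\ge(1+\xi)^2$ when $p\ge4$.

The function $e^H$ is concave in $\beta$, because $\log^2(1+1/\beta)\le1/(\beta(1+\beta))$. It equals 1 at $\beta=0$ and 4 at $\beta=1$, and its asymptotic slope is $e$. Hence
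$$e^H\ge1+3\beta\quad(\beta\le1),\qquad e(\beta+0.47)\le e^H\le4\beta\quad(\beta\ge1).\tag{17}$$

### D.1 The single-equation term

We claim that
$$\frac{dG}{d\log D_P}=\frac{pR}{(R+P)^2}.\tag{18}$$
Set $q=e^{-\eta}$. Then $R=\sinh P\eta/\sinh\eta$, $T=\tanh(p\eta/2)$ and $\log D_P=\log R-(P-1)\eta$. With primes denoting $\eta$-derivatives, $T'=pT/\sinh p\eta$, and (18) is equivalent to
$$T\Big[\frac{(R-1)(R+P)}{\sinh p\eta}+R'\Big]=(P-1)R.$$
Let $U=(\sinh P\eta-\sinh\eta)/\sinh p\eta$. The addition formulas give $T(U+\cosh P\eta)=\sinh P\eta$ and $T(U-\cosh\eta)=-\sinh\eta$. Multiplying these by $P$ and $R$, adding, and dividing by $\sinh\eta$ proves the claim.

The right side of (18) increases with $q$, so $G$ is a convex function of $\log D_P$. With $G(1)=(p-2)/(2P)$, this and $R\ge P$ give
$$\frac{\log D_P}{\log P}\ge\frac G{G(1)}\ge k.$$
The first inequality is due to Subag [10], whose proof includes a numerical step.

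Put $\Theta=\beta[\log P-\varepsilon^2G(1)]$. Since $1+2\Phi(y)\le y^2/2$ for $y\ge2$,
$$2\Sigma/\alpha\le\Theta+\log\Lambda-w,\tag{19}$$
with equality at $y=2$. At $y=2$ we have $\Theta=\beta\theta_p$, where $\theta_p=\log P-2(p-2)/p$ increases with $p$, $\theta_3>0.026$ and $\theta_4>0.098$.

Whenever $\Theta\ge0$, the first term of (14) is at most $-\Theta k$. We obtain two bounds:
$$\bar\Psi\le K-\log D+wk,\tag{20}$$
$$\bar\Psi\le-(2\Sigma/\alpha)k+\mathcal B,\qquad \mathcal B=K-\log D+k\log\Lambda.\tag{21}$$

### D.2 The multiplier term

**Lemma 7.** *For $0<q<1$,*
$$e^{-K}\ge1-z+(1+\beta)\tau z,\tag{22}$$
$$e^{-K}\ge(\Lambda/p)\,[z+\gamma(1-z)].\tag{23}$$

*Proof.* Put $X=z(1-s^2)/(1-z)$ and $r=(1+\rho)/(1+s)\in(0,1]$. Then
$$e^{-K}=\inf_\rho\frac{(1-z)(1+X)^{1+\beta}}{1-\rho^2},\qquad \frac{1-s^2}{1-\rho^2}=\frac\tau r,\qquad \frac{r(1-r)}{1-\rho^2}=\frac{t^2}{(1+s)^2}\ge\frac{t^2}4.$$
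Bernoulli's inequality gives (22). For (23) it suffices to show, with $Y=e^HX$, that
$$(1+X)^{1+\beta}\ge rY+(4e^H/\ell)\,r(1-r).\tag{24}$$
The minimum of $(1+X)^{1+\beta}-rY$ over $X>-1$ is $e^Hr(1-r^{1/\beta})$. For $\beta\ge1$ this is at least $e^Hr(1-r)/\beta$, which proves (24).

Let $\beta\le1$. The same minimization with $r=1$ gives $(1+X)^{1+\beta}\ge Y$, which implies (24) when $Y\ge4$. The function $(1+X)^{(1+\beta)/2}$ is concave in $Y$, equals 1 at $Y=0$, and is at least 2 at $Y=4$. Thus for $Y\le4$,
$$(1+X)^{1+\beta}\ge(1+Y/4)^2\ge rY+4r(1-r).\qquad∎$$

By (20) and (22), $\bar\Psi\le-q^2+O(q^3)$ near zero. To prove (16) when $\Theta\ge0$, it is therefore enough to bound $\bar\Psi$ by a negative constant on each interval $[q_0,1)$ with $q_0>0$.

### D.3 Theorem 2(a) for $p\ge4$

Define $V_+$ by $\gamma=2$, that is,
$$V_+^2=\frac{4\beta P}p\Big(1+\frac1{2\ell}\Big).$$
For $\gamma\ge2$ we are on the marginal branch, and $w=4\beta P/(p\kappa)\le\frac12$.

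*Positivity at $V_+$.* If $\beta\ge1$, then $\Lambda\ge pe/8$ and $w=P/(2p)$, so
$$2\Sigma/\alpha\ge\theta_p+\log(pe/8)-P/(2p).$$
The right side increases with $p$ and exceeds $0.02$ at $p=4$. If $\beta\le1$, put $u=e^{-H}$. Then $\Lambda=p/(2+u)$, and (17) gives $w\le2\beta u\le\frac23(1-u)$. Hence $\log\Lambda-w\ge\log2-\frac23>0$.

Thus $V_{\rm c}<V_+$. Since (6) is strictly concave in $v^2$, we have $\Sigma>0$ on $(V_{\rm c},V_+]$.

*Small overlaps: $\xi+\xi^2\le1$.* Here $D(1-z)\ge(1+\xi)^3(1-\xi)\ge1+\xi$. By (20) and (22),
$$\bar\Psi\le-\log(1+\xi)+\frac\xi{1+\xi}<0.$$

*Large overlaps: $\xi+\xi^2\ge1$.* We have $\gamma\Lambda=pt^2e^H/\ell\ge2$. For $\beta\le1$ this follows from $t^2\ge2/3$, and for $\beta\ge1$ from $t^2\ge8/9$ and $e^H/\ell\ge e/4$. Hence $-T\log\Lambda\le(1-z)\log(\gamma/2)$.

The weighted arithmetic–geometric mean inequality gives $z+\gamma(1-z)\ge(2-z)(\gamma/2)^{1-z}$. So (23) and $D\ge p\xi$ give
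$$\mathcal B\le-\log[\xi(2-\xi^2)]\le0.$$
Now (21) proves (16).

### D.4 Theorem 2(a) for $p=3$

Here $\xi=q^2$ and $D=1+\xi+\xi^2$. On the marginal branch $w=8\beta/(3\kappa)\le2/(3\gamma)$, with equality for $\beta\ge1$.

Define $V_+$ as the first value of $v$ at which $\gamma=2-9w/8$. As $\gamma$ decreases from infinity, this happens no later than $\gamma=3/2$. Up to $V_+$ we therefore have
$$y=2,\qquad w\le4/9,\qquad\gamma\ge2-9w/8\ge3/2.$$

*Positivity at $V_+$.* If $\beta\ge1$, then $\kappa=6\beta$ and $w=4/9$. By (17),
$$\frac{2\Sigma}\alpha\ge\frac59-\log2+0.026\beta+\frac{0.3}{\beta+0.47}\ge-0.138+2\sqrt{0.0078}-0.013>0.$$
If $\beta\le1$, put $u=e^{-H}$. Then (17) gives $u\le1-9\gamma w/8$, so
$$\frac3\Lambda=\gamma+u\le3-\frac{27}8w+\frac{81}{64}w^2<3\Big(1-w+\frac{w^2}2-\frac{w^3}6\Big)\le3e^{-w}.$$
Again $\Sigma>0$. As before, $V_{\rm c}<V_+$ and $\Sigma>0$ on $(V_{\rm c},V_+]$.

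*Small overlaps: $\xi\le5/8$.* We have $(1+\beta)\tau\ge\beta/\kappa=3w/8$. By (20) and (22), it suffices to prove
$$D(1-z+3wz/8)>e^{wk}.$$
By convexity in $w$, only the endpoints need checking. At $w=0$ the left side is $1+\xi(1-\xi^2-\xi^3)>1$. At $w=4/9$ it is
$$1+\xi\big(1+\tfrac16\xi-\tfrac56\xi^2-\tfrac56\xi^3\big)\ge1+0.57\xi,$$
while $k\le1.06\,\xi$ gives $e^{4k/9}\le1+0.55\xi$.

*Large overlaps: $d=1-\xi\le3/8$.* By (18), the derivative of $\varepsilon^2G-\log D_P$ with respect to $\log D_P$ is $-[(1-q)/(1+q)]^4$. Its magnitude here is at most $8^{-4}$. Integrating from $q=1$ gives
$$\varepsilon^2G-\log D_P\le-\theta_3+d/4096\le-\theta_3(1-d/100).$$
Also $\gamma\Lambda=3t^2e^H/\ell\ge\min(9/5,\,9e/14)>e^{4/9}$, so $w-\log\Lambda\le\log\gamma$. Using equality in (19), together with (23), we get
$$\bar\Psi\le-\frac{2\Sigma}\alpha\Big(1-\frac d{100}\Big)-\Big[Q-\frac d{100}\log\gamma\Big],\qquad Q=\log\frac{D\,[z+\gamma(1-z)]}3+wT.$$
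The last bracket increases with $\gamma$, so we may set $\gamma=2-9w/8\le2$. It then suffices to show $Q\ge d/100$. Since $Q$ is now concave in $w$, we again check the endpoints.

At $w=0$,
$$e^Q=1+\tfrac d3(\xi^3+2\xi^2+\xi-1)\ge1+d/6.$$
At $w=4/9$ we use $T\ge\frac34d+\frac38d^2$. This is equivalent to $(1-q)^2(3q^4+9q^3+6q^2-3q-1)\ge0$, which holds for $q\ge3/4$. It gives
$$e^Q\ge\Big[1-\frac{d^2}6(7-5d+d^2)\Big]\Big[1+\frac d3+\frac{d^2}6\Big]\ge1+d\Big(\frac13-d+\frac{4d^2}9-\frac{d^3}{12}\Big)\ge1+\frac d{70}.$$
The last step holds because the cubic in parentheses decreases on $[0,3/8]$ and exceeds $0.016$ at $3/8$. At both endpoints $Q\ge d/100$, which proves (16).

### D.5 Theorem 2(b) and (c)

Put $\Delta=\beta\log(1+1/\beta)<1$. The hypothesis in (b) is $2\Sigma/\alpha>\Delta$. Since $\kappa\ge\beta$, we have $\log\Lambda\le\log p+\Delta$.

We first check that $\Theta\ge0$. If not, then $y>2$, and (19) gives $w<\log p$ in case (b) and $w<1+\log p$ in case (c). By (7), $\varepsilon^2=(1+g^2)w\le\min(2w,w+2)$. In both cases
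$$\varepsilon^2<2\log p\le\frac{2P\log P}{P-1},$$
which means $\Theta>0$, a contradiction.

By (22) and concavity of the logarithm, $K\le z\log\frac{1+\kappa}{1+\beta}\le k\log\frac{1+\kappa}{1+\beta}$. Hence
$$\mathcal B\le k(\log p+\Delta)-\psi(k),\qquad\psi(k)=\log(1+Pq^p)=\log\frac{2+(P-1)k}{2-k}.\tag{25}$$
The function $\psi$ is concave for $k\le(P-2)/(P-1)$ and convex afterward. It has $\psi(0)=0$, $\psi(1)=\log p$ and $\psi'(1)=2P/p$.

*Case (b).* For $p\ge5$ we have $2P/p<\log p$. Thus $\psi(k)\ge k\log p$ on the convex part, and then also on the concave part. By (21) and (25), $\bar\Psi\le-(2\Sigma/\alpha-\Delta)k$, which proves (16).

*Case (c).* Appendix D.3 covers $\gamma\ge2$, so assume $\gamma\le2$. Then (17) gives $\Lambda\ge pe^H/(1+2\ell)\ge p/3\ge2^9$. It suffices to show $\mathcal B\le0$.

For $k\le2/3$, this follows from (25), concavity, and
$$\psi(2/3)=\log\frac{p+1}2\ge\frac23(1+\log p).$$
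For $k\ge2/3$, we have $\log(1/\xi)\le\log q^{-p}=2\operatorname{artanh}T\le3T\log2$. Then (23) and $D\ge p\xi$ give
$$\mathcal B\le3\log(1/\xi)-T\log\Lambda\le T(9\log2-\log\Lambda)\le0.$$

Condition (16) therefore holds in all three cases, and Lemma 6 proves Theorem 2. ∎
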